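\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Av}{{\mathbb E}}
\newcommand{\ii}{{\mathrm i}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\title[Symplectic automorphisms of large prime order]{Symplectic automorphisms of large prime order of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a symplectic automorphism of prime order $p$ of an arbitrary hyperk\"ahler manifold of dimension $2n$, we show that every finite limit of $2n/p$, as $p\to\infty$, is a positive integer. The reason is that the tangent representation at each fixed point is close to a multiple of the regular representation, as it is for the translations of generalized Kummer manifolds. In particular $p\le(2+o(1))n$. This extends Nikulin's bound for K3 surfaces to all dimensions and deformation types, with the optimal order of growth.
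\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$, and the goal of the paper is Theorem \ref{main}.

A hyperk\"ahler manifold is here a simply connected compact K\"ahler manifold $X$ such that $H^0(X,\Omega_X^2)$ is spanned by a symplectic form $\sigma$. An automorphism is \emph{symplectic} if it preserves $\sigma$. In dimension two, Nikulin \cite{Ni79} proved the following:

\begin{theorem}\label{nikulin}
A symplectic automorphism of prime order $p$ of a K3 surface has $p\le7$.
\end{theorem}

For deformations of Hilbert schemes of K3 surfaces, Mongardi \cite{Mo16} obtained $p\le11$. See \cite{FWZ26} and \cite{DMMN26} for recent work on known deformation types. Such results come from the representation
$$\rho_2:{\rm Aut}\,(X)\to{\rm GL}\,(H^2(X,\Z)).$$
Its kernel is a finite group of symplectic automorphisms, which lattice theory does not see. This kernel can contain large primes. Let $K_n(A)$ be the generalized Kummer manifold of dimension $2n\ge4$ of a two-dimensional torus $A$. Beauville \cite{Be83b}, Boissi\`ere, Nieper-Wi{\ss}kirchen and Sarti \cite{BNS11}, and Oguiso \cite{Og20} established the following:

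\begin{theorem}\label{kummer}
For $K_n(A)$, the kernel of $\rho_2$ is $A[n+1]\rtimes\{\pm1\}$. It acts faithfully on the total cohomology. The fixed locus of a translation of order $p$ has $p^3$ components, each of dimension $2(n+1)/p-2$.
\end{theorem}

Jiang and Liu \cite{JL23} proved the faithfulness for all hyperk\"ahler fourfolds. Their proof uses the finite list of possible Betti numbers in that dimension.

We ask how large $p$ can be when nothing is assumed about $X$, and whether an automorphism of large order has to resemble a Kummer translation. Put $\zeta=e^{2\pi\ii/p}$. For a fixed point $x$ and $a\in\F_p$, let $m_a(x)$ be the multiplicity of the eigenvalue $\zeta^a$ on $T_xX$.

\begin{theorem}\label{main}
Let $g$ be a symplectic automorphism of odd prime order $p$ of a hyperk\"ahler manifold $X$ of dimension $2n$.
\begin{enumerate}
\item Each component of $X^g$ has dimension at most $2^{16}(2n/p)^3$.
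\item For every $K\ge1$ there is $p_0$, depending only on $K$, with the following property. If $p\ge p_0$ and $2n\le Kp$, then there is a positive integer $d$ such that
$$|2n-dp|\le\sum_{a\in\F_p}|m_a(x)-d|\le\frac{3p}{(\log p)^2}$$
for every point $x$ of the non-empty set $X^g$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{linear}
\begin{enumerate}
\item There is an absolute constant $C$ such that the order of any symplectic automorphism of prime order in dimension $2n$ satisfies
$$p\le2n+\frac{Cn}{(\log(n+1))^2}.$$
In particular this holds for every prime dividing $|{\rm Ker}\,\rho_2|$.
\item For any sequence of such automorphisms with $p\to\infty$, every finite limit point of $2n/p$ is a positive integer.
\end{enumerate}
\end{corollary}

By Theorem \ref{kummer}, every prime $p=n+1$ occurs. So (1) is asymptotically optimal up to a factor $2$. Likewise every positive even integer occurs in (2). We make no assumption on $b_2(X)$ or on Lagrangian fibrations.

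In Section \ref{dim} we prove Theorem \ref{main}(1), by restricting the IHX relation of Rozansky--Witten theory to the fixed locus. In Section \ref{pos} the same relation shows that each fixed component contributes positively to the holomorphic Lefschetz formula. This bounds a product of cyclotomic numbers from below. In Section \ref{prod} we show that such a bound forces almost constant multiplicities. The proof is completed in Section \ref{proof}, and Section \ref{rem} says what is left open.

\section{Preliminaries.}\label{prel}

Let $X,g,p$ be as in Theorem \ref{main}, and let $T$ be the holomorphic tangent bundle. Take the Ricci-flat metric in a $g$-invariant K\"ahler class. It is $g$-invariant and has holonomy ${\rm Sp}(n)$ (\cite{Be83a}). After scaling $\sigma$, we have $\sigma(x,jy)=\langle x,y\rangle$ for a parallel antilinear isometry $j$ of $T$ with $j^2=-1$. Sums over $e,f,u$ run over unitary frames. The tensor $\sum e\otimes je$ is parallel and skew.

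We recall some facts from \cite{RW97}, \cite[Theorem 2.6]{Ka99} and \cite[Sections 2, 3]{HS01}. The curvature has the form
$$\sigma(R(u,\bar v)x,y)=\Omega(jv,u,x,y),$$
where $\Omega$ is a symmetric $4$-linear form with $\Omega(jv,ju,jx,jy)=\overline{\Omega(v,u,x,y)}$. Let $\alpha(u,x,y)$ be the $(0,1)$-form $\bar v\mapsto\Omega(jv,u,x,y)$. Then $\alpha$ is a $\bar\partial$-closed form with values in ${\rm Sym}^3T^*$. Put
$$Q(x,y;z,w)=\sum_u\alpha(x,y,u)\wedge\alpha(z,w,ju).$$
The IHX relation says that the ${\rm Sym}^4T^*$-valued form
\begin{equation}\label{ihx}
Q(x,y;z,w)+Q(x,z;y,w)+Q(x,w;y,z)
\end{equation}
is $\bar\partial$-exact. Finally, the form
$$\theta=\sum_{e,f,u}\alpha(e,f,u)\wedge\alpha(je,jf,ju)$$
is $\bar\partial$-cohomologous to $\kappa\bar\sigma$ for a constant $\kappa>0$.

Let $F$ be a component of $X^g$. It is totally geodesic, and we have a parallel orthogonal decomposition into eigenbundles
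$$E:=T|_F=\bigoplus_{a\in\F_p}E_a,\qquad E_0=T_F,\qquad jE_a=E_{-a}.$$
Write $m_a=\rk E_a$ and $\dim F=2k$. The holonomy of $F$ lies in ${\rm Sp}(k)$. From now on forms are restricted to $F$, frames are adapted to the decomposition, and $R$ is the curvature form of $E$. By invariance, $\alpha$ vanishes on $E_a\otimes E_b\otimes E_c$ unless $a+b+c=0$.

Let $P=(P_{abc}(x,y,z))_{a+b+c=0}$ be a family of power series. We define a Dolbeault class $[P]$ on $F$, linear in $P$, by letting a monomial $x^iy^lz^q$ of $P_{abc}$ contribute
$$\sum_{e\in E_a,\ f\in E_b,\ u\in E_c}\alpha(R^ie,R^lf,R^qu)\wedge\alpha(je,jf,ju).$$
Then $[1]=\kappa\bar\sigma$, and $[P]$ is unchanged by permutations of the pairs $(a,x)$, $(b,y)$, $(c,z)$.

\begin{lemma}\label{rules}
\begin{enumerate}
\item If all $P_{abc}$ vanish on $x+y+z=0$, then $[P]=0$.
\item Let $r_a(x)$ be power series with $r_{-a}(-x)=-r_a(x)$. Let $r$ act on $E_a$ as $r_a(R)$, and put $\gamma(u)=\sum_e\alpha(u,re,je)$. Then
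$$-\sum_{u\in E_0}\gamma(u)\wedge\gamma(ju)\quad\text{represents}\quad2[r_a(x)r_b(y)].$$
\end{enumerate}
\end{lemma}

\begin{proof}
Any contraction of (\ref{ihx}) with parallel tensors and copies of the closed forms $R$ and $\alpha$ is exact.

The form $\alpha(Rx,y,z)+\alpha(x,Ry,z)+\alpha(x,y,Rz)$ is, up to sign, (\ref{ihx}) with $w\in T_F$ read as a $(1,0)$-form index. This gives (1).

In (2), $r$ is skew-adjoint for $\sigma$, so the tensor $\sum rf\otimes jf$ is symmetric. Also $\gamma$ vanishes on $E_a$ for $a\ne0$. Hence the form in question is $-\sum Q(re,je;rf,jf)$. By (\ref{ihx}) it is cohomologous to
$$\sum\bigl(Q(re,rf;je,jf)+Q(re,jf;je,rf)\bigr)=2\sum Q(re,rf;je,jf).$$
This proves Lemma \ref{rules}.
\end{proof}

\section{Proof of Theorem \ref{main}(1).}\label{dim}

Assume $k>0$. To a $(0,2)$-form $\eta$ on $F$ we attach the function $\eta(v)=\eta(\bar v,\overline{jv})$. We write $\eta\ge0$ if all its values are real and non-negative. It is then a $j$-invariant Hermitian form of the same rank as $\eta$.

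By Bochner's theorem, harmonic $(0,2)$-forms on $F$ are parallel. So the harmonic part of $\eta$ is obtained by transporting its values to a base point and averaging, over $F$ and over the closure of the holonomy group. Thus if $\eta\ge0$, its harmonic part is also non-negative, and $\eta$ vanishes on the kernel of its harmonic part.

The form $\sum\alpha(e,f,u)\wedge\alpha(je,jf,ju)$, summed over $e\in E_a$, $f\in E_b$, $u\in E_{-a-b}$, takes at $v$ the value
\begin{equation}\label{norm}
\sum\bigl(|\Omega(v,e,f,u)|^2+|\Omega(jv,e,f,u)|^2\bigr).
\end{equation}
Let $t(a,b)\ge0$ be its harmonic part. Then
$$t(a,b)=t(b,a)=t(a,-a-b)=t(-a,-b).$$
For $a\neq0$ put
$$\tau_a=\sum_{b\ne0,-a}t(a,b),\qquad\Theta=\sum_{a\ne0}\tau_a.$$

\begin{lemma}\label{tau}
Let $a\ne0$.
\begin{enumerate}
\item If $t(a,a)(v)=0$, then $t(a,b)(v)=0$ for all $b$.
\item $\rk\tau_a\le2m_a^2m_{2a}$.
\item $\tau_a\le(4/p)\Theta$.
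\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{rules}(2) to real constants $r_a=-r_{-a}$. The form $c(v,u)=\sum\Omega(v,u,re,je)$ satisfies $c(jv,ju)=-\overline{c(v,u)}$. So $-\gamma(u)\wedge\gamma(ju)$ takes at $v$ the value $|c(v,u)|^2+|c(jv,u)|^2$. Hence
\begin{equation}\label{psd}
\sum_{a,b}r_ar_b\,t(a,b)\ge0\quad\text{for every odd real function }r\text{ on }\F_p.
\end{equation}

(1) Evaluate all forms at $v$. By (\ref{psd}), the symmetric matrix $G(a,b)=t(a,b)-t(a,-b)$ is positive semi-definite. If $t(a,a)=0$, then $G(a,a)\le0$, so the $a$-th row of $G$ vanishes. Then $t(a,b)=t(a,-b)=t(a,b-a)$. So $t(a,b)$ is independent of $b$, and is zero.

(2) The form defining $t(a,a)$ is a sum of $N=m_a^2m_{2a}$ decomposable forms, so its $(N+1)$-st power is zero. Hence the parallel form $t(a,a)^{N+1}$ is exact, and thus zero. So $\rk t(a,a)\le2N$. Now use (1).

(3) Let $B_1,B_2$ be the $1$-periodic Bernoulli functions, with $B_1(0)=0$. Fix $l\ne0$ and take $r_a=B_1(la/p)$. Let $a+b+c=0$. If one of $a,b,c$ is zero, then $r_ar_b+r_br_c+r_cr_a\le0$. Otherwise $r_a+r_b+r_c=\pm1/2$, and therefore
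$$r_ar_b+r_br_c+r_cr_a=-\tfrac12\bigl(B_2(la/p)+B_2(lb/p)+B_2(lc/p)\bigr).$$
Symmetrizing (\ref{psd}), we obtain
$$\sum_{b\ne0}B_2(lb/p)\,\tau_b\le0\qquad(l\ne0).$$
For $l=0$ this sum is $\Theta/6$. Multiply by $1+\cos(2\pi la/p)$ and add over $l\in\F_p$. The result is at most $\Theta/3$. On the other hand $B_2(x)=\pi^{-2}\sum_{i\ge1}i^{-2}\cos2\pi ix$. So each $\tau_b$ receives a non-negative coefficient, which is at least $p/(2\pi^2)$ for $b=\pm a$. Hence $\tau_a\le\pi^2\Theta/(3p)$. This proves Lemma \ref{tau}.
\end{proof}

The next lemma uses the irreducibility of $X$. Its last step follows Verbitsky's study \cite{Ve98} of deformations of trianalytic subvarieties.

\begin{lemma}\label{definite}
$\Theta$ is positive definite.
\end{lemma}

\begin{proof}
Suppose that its kernel $D$, a parallel $j$-invariant subbundle, is non-zero. As $p$ is odd, $t(a,a)\le\Theta$ for $a\ne0$. By Lemma \ref{tau}(1) and (\ref{norm}),
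\begin{equation}\label{flat}
\Omega(v,e,\cdot,\cdot)=0\qquad(v\in D,\ e\in E_a,\ a\ne0).
\end{equation}
A finite \'etale cover of $F$ is the Riemannian product of a flat torus and of hyperk\"ahler manifolds (\cite{Be83a}). Either $D$ is tangent to the torus, or it contains $T_Z$ for a hyperk\"ahler factor $Z$.

In the first case $\Omega(v,\cdot,\cdot,\cdot)=0$ for $v\in D$. Then $\theta$ vanishes on $D$, and so does its harmonic part $\kappa\bar\sigma$. This is absurd.

In the second case the normal bundle of the immersion $Z\to X$ is flat by (\ref{flat}). It is trivial, as $\pi_1(Z)=1$. Embed $Z$ in a tubular neighborhood which is \'etale over $X$. Since $H^1(Z,\mathcal O_Z)=0$, Kodaira's theorem \cite{Ko62} says that the deformations of $Z$ are unobstructed. They are therefore the fibers $Z_s$ of a proper holomorphic submersion $s=(s_1,s_2,\dots)$ defined near $Z$.

Each $Z_s$ is a complex submanifold homologous to $Z$, so it has the same volume as $Z$. The submanifold $Z$ is calibrated by each of the three K\"ahler forms. By Wirtinger's inequality so is $Z_s$, that is, $Z_s$ is quaternionic.

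The orthogonal complement of the fibers is then their $\sigma$-orthogonal complement, which is spanned by the Hamiltonian vector fields of the $s_i$. It is integrable, because the brackets $\{s_i,s_l\}$ are constant on the compact fibers. Its leaves are quaternionic too. Quaternionic submanifolds are totally geodesic, so the metric is a product on an open set. As the metric is real analytic, this contradicts the irreducibility of the holonomy. This proves Lemma \ref{definite}.
\end{proof}

Take traces relative to $\Theta$. By Lemma \ref{tau},
$$2k=\sum_{a\ne0}\tr(\Theta^{-1}\tau_a)\le\frac4p\sum_{a\ne0}\min(2k,\,2m_a^2m_{2a}).$$
Put $\delta=2n/p$. At most $p/16$ indices have $m_a>16\delta$. So at most $p/8$ indices have $\max(m_a,m_{2a})>16\delta$. It follows that $2k\le k+8(16\delta)^3$. This completes the proof of Theorem \ref{main}(1).

\section{Positivity of the local Lefschetz numbers.}\label{pos}

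In this section we prove:

\begin{proposition}\label{lef}
There are integers $N_k\ge1$, depending only on $k$, with $N_0=1$, such that the following holds. The set $X^g$ is non-empty. For each component $F$, of dimension $2k$, and each $l\in\F_p^\times$,
$$\prod_{a\ne0}|1-\zeta^{la}|^{m_a}\ge\frac1{(n+1)N_k\,p^{2k}}.$$
\end{proposition}

Let $\delta_{a0}$ be the Kronecker symbol, and put
$$r_a(x)=\frac12\coth\Bigl(\frac x2+\frac{\pi\ii a}p\Bigr)-\frac{\delta_{a0}}x,\qquad\phi_a(x)=\int_0^xr_a.$$
Define classes $v_q\in H^{q,q}(F)$ by
$$v=\sum_qv_q=\exp\Bigl(-\frac12\sum_a\sum_x\phi_a(x)\Bigr),$$
where $x$ runs over the Chern roots of $E_a$. The automorphism $g$ acts trivially on $H^*(X,\mathcal O_X)=\C[\bar\sigma]/(\bar\sigma^{n+1})$. Since $c_1(E)=0$, the holomorphic Lefschetz formula \cite{AS68} reads
\begin{equation}\label{AS}
n+1=\sum_F\int_F\frac{{\rm td}(F)}{\prod_{a\ne0}\prod_x(1-\zeta^{-a}e^{-x})}=\sum_F\frac{\int_Fv^2}{\prod_{a\ne0}|1-\zeta^a|^{m_a}}.
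\end{equation}

On $F$, let $L$ be multiplication by $\sigma$ and let $\Lambda=\frac12\sum_{u\in E_0}\iota_{ju}\iota_u$. The pairs $(L,\Lambda)$ and $(\bar L,\bar\Lambda)$ generate commuting $\mathfrak{sl}_2$-actions on forms. They preserve harmonic forms.

For $g={\rm id}$ one has $v={\rm td}^{1/2}$. In that case the next lemma is the wheeling identity used in \cite{HS01} and \cite{NW03}, and the Lefschetz decomposition in the lemma after it is due to Jiang \cite{Ji23}. The identity for $\coth$ below is the one behind the classical dynamical Yang--Baxter equation, as in \cite{AM00}.

\begin{lemma}\label{wheel}
$\Lambda v_q=\kappa'\bar Lv_{q-2}$, where $\kappa'=\kappa/(192\pi^2)$.
\end{lemma}

\begin{proof}
Put $\Phi=\sum_a\tr\phi_a(R|_{E_a})$ and $R_u=\iota_uR$. Since $\tr B=\sum\sigma(Be,je)$, we have $\iota_u\Phi=\tr(R_ur)=\gamma(u)$ in the notation of Lemma \ref{rules}.

Expand a vector $w$ as $\sum\sigma(w,jf)f$ and use the skew-adjointness of $R$. This gives
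\begin{align*}
\sum_u\tr_{E_a}(R^iR_{ju}R^lR_u)&=(-1)^l\sum\alpha(ju,f,je)\wedge\alpha(u,R^ie,R^ljf)\\
&=(-1)^l\sum\alpha(R^ie,R^lf,u)\wedge\alpha(je,jf,ju),
\end{align*}
where $u\in E_0$, $e\in E_a$ and $f\in E$. Now $\iota_{ju}R^q=\sum_{i+l=q-1}R^iR_{ju}R^l$ and $r_a(-y)=-r_{-a}(y)$. Hence the class of $\Lambda\Phi$ is
$$\frac12\Bigl[\delta_{c0}\,\frac{r_a(x)+r_b(y)}{x+y}\Bigr].$$
By the Leibniz rule and Lemma \ref{rules}(2), we get in cohomology
$$\Lambda e^{-\Phi/2}=\frac14e^{-\Phi/2}[P],\qquad P_{abc}=r_a(x)r_b(y)-\delta_{c0}\frac{r_a(x)+r_b(y)}{x+y}.$$
Put $h_a(x)=r_a(x)+\delta_{a0}/x$. On $x+y+z=0$ we have $\frac1{xy}+\frac1{yz}+\frac1{zx}=0$. So the sum of the three cyclic permutations of $P$ equals there
$$h_a(x)h_b(y)+h_b(y)h_c(z)+h_c(z)h_a(x).$$
This is $-1/4$, by the addition formula for $\coth$. By Lemma \ref{rules}(1), $[P]=-\kappa\bar\sigma/12$. Finally, $v_q$ is $(\ii/2\pi)^q$ times the $(q,q)$-part of $e^{-\Phi/2}$. This proves Lemma \ref{wheel}.
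\end{proof}

\begin{lemma}\label{positive}
$\int_Fv^2\ge\int_Fv_{2k}>0$. The number $C_F=\int_Fv_{2k}$ does not change when $g$ is replaced by $g^l$, $l\ne0$.
\end{lemma}

\begin{proof}
For a form $w$, define $w^\dagger$ by
$$w^\dagger(x_1,\dots,\bar y_1,\dots)=\overline{w(jx_1,\dots,\overline{jy_1},\dots)}.$$
This is a parallel antilinear ring automorphism fixing $\sigma$ and $\bar\sigma$. The symmetry of $\Omega$ gives $R(jx,\overline{jy})=-R(y,\bar x)$, so $\dagger$ fixes the real Chern forms of each $E_a$. The coefficient of $x^q$ in $\phi_a$ lies in $\ii^q\mathbb R$. Hence
$$v_q^\dagger=\bar v_q=(-1)^qv_q.$$

Call $w$ primitive if $\Lambda w=\bar\Lambda w=0$. A primitive $(i,i)$-form satisfies
\begin{equation}\label{HR}
(-1)^i\,w\wedge w^\dagger\wedge(\sigma\bar\sigma)^{k-i}\ge0.
\end{equation}
Indeed, the primitive $(i,0)$-forms at a point are an irreducible ${\rm Sp}(k)$-module. So on them $\xi\wedge\xi'^\dagger\wedge\sigma^{k-i}=\epsilon\langle\xi,\xi'\rangle\sigma^k$ for a constant $\epsilon$. Write $w$ as a sum of products $\xi\wedge\bar\eta$ of such forms. The left side of (\ref{HR}) becomes $|\epsilon|^2|w|^2(\sigma\bar\sigma)^k$.

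Let $q\le k$. Lemma \ref{wheel} and its conjugate give $L\Lambda v_q=\bar L\bar\Lambda v_q$. On the Lefschetz component $L^s\bar L^{s'}w$ of a $(q,q)$-class, these two operators have the eigenvalues $s(k-q+s+1)$ and $s'(k-q+s'+1)$. So only components with $s=s'$ occur:
$$v_q=\sum_s(\sigma\bar\sigma)^sw_s,\qquad w_s\text{ primitive},\quad w_s^\dagger=(-1)^qw_s.$$
Next, $\Lambda^{k-q}v_{2k-q}=(\kappa'\bar L)^{k-q}v_q$, and $\Lambda^{k-q}$ is injective in holomorphic degree $2k-q$. Hence
$$v_{2k-q}=\sum_sc_s(\sigma\bar\sigma)^{k-q+s}w_s,$$
with constants $c_s>0$ depending only on $k,q,s,\kappa$. Components with different $s$ are orthogonal. So (\ref{HR}) gives $\int_Fv_qv_{2k-q}\ge0$. The case $q=0$ shows that $v_{2k}$ is a positive multiple of $(\sigma\bar\sigma)^k$, with a factor depending only on $k$ and $\kappa$. This proves Lemma \ref{positive}.
\end{proof}

For $a\ne0$, the coefficient of $x^q$ in $\phi_a$ is a universal rational polynomial, of degree at most $q$, in
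$$(\zeta^a+1)/(\zeta^a-1)\in p^{-1}\Z[\zeta].$$
Power sums of Chern roots are integral classes. So $N_kp^{2k}C_F\in\Z[\zeta]$ for a positive integer $N_k$ depending only on $k$, and we may take $N_0=1$. By Lemma \ref{positive}, this number is positive and equal to all its Galois conjugates. Thus it is at least $1$.

Now apply (\ref{AS}) to $g^l$. All its terms are positive, so each is at most $n+1$. This proves Proposition \ref{lef}.

\section{Products over roots of unity.}\label{prod}

This section is independent of the geometry. For a function $h$ on $\F_p$, the mean $\Av h$ and the norms $\|h\|_q$ refer to the uniform probability measure. We put $\hat h(\xi)=\Av_s\,h(s)\zeta^{-\xi s}$.

Fix $K\ge1$. Let $m:\F_p\to\Z_{\ge0}$ be an even function with $m(0)=0$ and mean $\delta\le K$. Assume that, for some $0\le\lambda\le K\log p$,
\begin{equation}\label{hyp}
f(\xi):=-\sum_{a\ne0}m(a)\log|1-\zeta^{\xi a}|\le\lambda\qquad(\xi\ne0).
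\end{equation}
In the whole section $p$ is sufficiently large in terms of $K$, and implied constants may depend on $K$.

\begin{proposition}\label{equi}
\begin{enumerate}
\item $\|m-\delta\|_1\le(\log p)^{-2}$.
\item If $\sum m(a)=2n>0$ and $\lambda=\log(n+1)$, then $\delta>(\log p)^{-7/4}$.
\end{enumerate}
\end{proposition}

This is a relative of the Erd\H os--Szekeres product problem, for which M\"obius inversion was used by Bourgain and Chang \cite{BC18}. The third moment argument for (2) is known from spectral graph theory (see \cite{BRST23}). The iteration in Lemma \ref{period} is modelled on Green and Konyagin \cite{GK09}.

We use two standard results.

(a) For a character $\chi$ modulo $p$ with $\chi^2\ne1$, one has $|L(1,\chi)|\gg1/\log p$. For the quadratic character, Siegel's theorem gives $L(1,\chi)\gg p^{-1/4}$ (\cite[Theorems 11.4, 11.14]{MV07}).

(b) For a non-empty $S\subset\F_p$ put $\beta_S(\xi)=|S|^{-1}\sum_{s\in S}\zeta^{\xi s}$. Suppose $S$ has density at least $e^{-D}$, where $D\ge1$. Then there are $O(D/\eta^2)$ elements of $\F_p$ such that every $\xi$ with $|\beta_S(\xi)|\ge\eta$ is a combination of them with coefficients $0,\pm1$ (Chang \cite{Ch02}).

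For $1\le t<p$ put
$$w_t=\sum_{i\ge0}\Bigl(\frac1{ip+t}-\frac1{ip+p}\Bigr),\qquad\frac1t-\frac1p\le w_t\le\frac1t.$$
Summing in blocks of length $p$, we find
$$\sum w_t=\log p,\qquad\sum w_tz^t=-\log(1-z),\qquad\sum w_t\chi(t)=L(1,\chi)$$
for $z^p=1\ne z$ and $\chi\ne1$. Define
$$W(s)=\sum_tw_t\,m(s/t),\qquad P=\delta\log p+\lambda1_{\{0\}}-W.$$
Then $\hat P(0)=\lambda/p$, and for $\xi\ne0$,
\begin{equation}\label{Phat}
\hat P(\xi)=\frac\lambda p-\sum_tw_t\,\hat m(t\xi)=\frac{\lambda-f(\xi)}p\ge0.
\end{equation}
Hence all moments $\Av P^q$ are non-negative, and $|P|\le\sum\hat P(\xi)=P(0)\ll\log p$. As $W\ge(1-1/p)m$, we also have $m\ll\log p$.

\begin{proof}[Proof of Proposition \ref{equi}(2)]
Suppose $\delta\le(\log p)^{-7/4}$, and put $b=\delta\log p$. Then $b=o(1)$ and $pb^3=o(n)$. From $\Av P^3\ge0$ and the integrality of $m$ we get
$$(\lambda+b)^3\ge\sum_{s\ne0}(W(s)-b)^3\ge2n(1-1/p-b)^3-pb^3=(2-o(1))n.$$
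But $(\log(n+1))^3\le1.8n$ for all $n\ge1$. For $n\ge3$ this follows from $(\log x)^3\le(3/e)^3x$, and $n=1,2$ are checked directly. This is a contradiction.
\end{proof}

We turn to (1), which needs four lemmas. Put
$$\ell=\log\log p,\qquad B=\ell^7,\qquad M=2\lceil\ell^{50}\rceil,\qquad T_0=e^{\ell^3},\qquad T_1=e^{\sqrt{\log p}}.$$
With $\mu$ the M\"obius function, put
$$u(\xi)=-\sum_{t\le T_1}\frac{\mu(t)}t\hat P(t\xi),\qquad\rho(\xi)=\sum_{t\le T_1}\frac1t\hat P(t\xi).$$
Thus $|u|\le\rho$ and $\sum\rho(\xi)\ll(\log p)^2$.

\begin{lemma}\label{mobius}
We have $m(s)=\delta+\sum_{\xi\ne0}u(\xi)\zeta^{\xi s}+m'(s)$, where $\|m'\|_2\le T_1^{-1/6}$ and $\|m'\|_\infty\ll(\log p)^2$.
\end{lemma}

\begin{proof}
Only the $L^2$ bound needs proof. For a function $h$ on $\F_p^\times$ put $\langle h,\chi\rangle=\sum h(\xi)\bar\chi(\xi)$. Then $\|m'\|_2^2$ is the mean over $\chi$ of $|\langle\hat m-u,\chi\rangle|^2$.

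For $\chi=1$ the pairing is $O((\log p)^2)$, since $\sum_{\xi\ne0}\hat m(\xi)=-\delta$. Put $V(\chi)=\sum_{t\le T_1}\mu(t)\chi(t)/t$. For $\chi\ne1$, (\ref{Phat}) gives
$$\langle\hat m-u,\chi\rangle=\langle\hat P,\chi\rangle\bigl(V(\chi)-L(1,\chi)^{-1}\bigr).$$
By (a), this is $O(p^{1/4}\log p)$ for the quadratic character. For the others it is $O((\log p)^2|1-V(\chi)L(1,\chi)|)$.

By orthogonality, $L(1,\chi)$ differs from $\sum_{t\le T_1}\chi(t)/t$ by $O(1/T_1)$ in mean square. The product of this finite sum with $V(\chi)$ is
$$1+\sum_{T_1<t\le T_1^2}b_t\chi(t)/t,$$
where $b_t\ll t^{1/4}$ by the divisor bound. As $T_1^2<p$, the last sum has mean square $O(T_1^{-1/2})$. Since $|V|\le\log p$, we get $\|m'\|_2^2\ll(\log p)^4T_1^{-1/2}$. This proves Lemma \ref{mobius}.
\end{proof}

\begin{lemma}\label{mult}
If $|\theta_\xi|\le1$ for all $\xi$, then $\|\sum_\xi\theta_\xi\rho(\xi)\zeta^{\xi s}\|_M\le B$.
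\end{lemma}

\begin{proof}
Put $\Psi(s)=\sum_{T_0<t\le T_1}t^{-1}\zeta^{s/t}$, where $s/t$ is computed in $\F_p$. We first show
\begin{equation}\label{Psi}
\|\Psi\|_{2M}\ll(\log p)^{-4}.
\end{equation}
Let $y=(\log p)^{12}$ and $\epsilon=1/\log y$. The letter $q$ now denotes primes. By Rankin's trick, the $t$ with no prime factor above $y$ contribute at most
$$T_0^{-\epsilon}\prod_{q\le y}(1-q^{\epsilon-1})^{-1}\le e^{-\ell^2/12}\ell^{O(1)}.$$
Write any other $t$ as $t'q$, with $q$ its largest prime factor. For fixed $t'$, the prime $q$ runs over a subset $I$ of $(y,T_1]$.

The $2M$-th moment of $\sum_{q\in I}q^{-1}\zeta^{s/q}$ is a weighted count of the solutions of $\sum_{i\le M}1/q_i=\sum_{i\le M}1/q_i'$ in $\F_p$. We count them by Karatsuba's device of clearing denominators. Since $2MT_1^{2M}<p$, the equation holds in $\mathbb Q$. Since $M<y$, the $q_i'$ are then a permutation of the $q_i$. So the moment is at most $M!\,(\sum_Iq^{-2})^M$, and the norm is $O(\sqrt{M/y})$. Summing over $t'$ with weights $1/t'$ gives (\ref{Psi}).

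Call $h$ negligible if $\|h\|_\infty\le(\log p)^4$ and $\|h\|_2\le T_1^{-1/7}$. By interpolation, $\|h\|_{2M}$ is then smaller than any fixed power of $1/\log p$. We have
$$P(s)=\lambda1_{\{0\}}(s)+\sum_tw_t\bigl(\delta-m(s/t)\bigr).$$
The first term is negligible. The sum over $t\le T_0$ is bounded above by $O(\ell^3)$, because $m\ge0$. In the sum over $t>T_0$ we insert Lemma \ref{mobius}. The contribution of $m'$ is negligible. What remains is $-\sum_{\xi\ne0}u(\xi)\Psi'(\xi s)$, where $\Psi'(s)=\sum_{t>T_0}w_t\zeta^{s/t}$. Since $\Psi'-\Psi$ is negligible, this has $L^{2M}$-norm $o(1)$ by (\ref{Psi}).

So the positive part of $P$ has $L^{M+1}$-norm $O(\ell^3)$. As $M+1$ is odd and $\Av P^{M+1}\ge0$, the same holds for the negative part. Hence $\|P\|_M\ll\ell^3$. Now
$$\sum_\xi\rho(\xi)\zeta^{\xi s}=\sum_{t\le T_0}\frac{P(s/t)}t+\sum_\xi\hat P(\xi)\Psi(\xi s).$$
By (\ref{Psi}) and $\hat P(0)=\lambda/p$, this has $L^M$-norm $O(\ell^6)$. Since $M$ is even and $\rho\ge0$, expanding the $M$-th moment shows that the factors $\theta_\xi$ cannot increase the norm. This proves Lemma \ref{mult}.
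\end{proof}

Put $\eta=1/(100B)$.

\begin{lemma}\label{test}
\begin{enumerate}
\item If the product of the densities of $S_1,\dots,S_r$ is at least $2^{-M}$, then $\sum_\xi\rho(\xi)\max_i|\beta_{S_i}(\xi)|\le2B$.
\item If $S$ has density at least $e^{-\ell^{17}}$, then
$$\sum_{|\beta_S(\xi)|<\eta}\rho(\xi)|\beta_S(\xi)|\le\frac1{20}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_\xi$ be functions on $\F_p^r$ with $|\theta_\xi|\le1$ and
$$\theta_\xi(z_1+s,\dots,z_r+s)=\zeta^{\xi s}\theta_\xi(z).$$
Apply Lemma \ref{mult} on each line parallel to the diagonal. It shows that $\sum\rho(\xi)\theta_\xi$ has $L^M$-norm at most $B$ on $\F_p^r$. By H\"older's inequality, its mean over any set of density at least $2^{-M}$ has modulus at most $2B$.

For (1), use the set $S_1\times\dots\times S_r$. Take for $\theta_\xi$ a suitable unimodular multiple of $\zeta^{\xi z_i}$, where $i$ attains the maximum.

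For (2), use $S^r$ with $r=\lceil\ell^2/\eta^2\rceil$. Its density is $e^{-O(\ell^{33})}$. The function $Y_\xi=r^{-1}\sum_i\zeta^{\xi z_i}$ has mean $\beta_S(\xi)$ on $S^r$. If $|\beta_S(\xi)|<\eta$, Hoeffding's inequality shows that $|Y_\xi|>2\eta$ on a proportion at most $4e^{-\ell^2/4}$ of $S^r$. For such $\xi$, take for $\theta_\xi$ a suitable unimodular multiple of $Y_\xi1_{|Y_\xi|\le2\eta}/(2\eta)$. For the other $\xi$, take $\theta_\xi=0$. The sum in (2) is then at most $4\eta B+o(1)$. This proves Lemma \ref{test}.
\end{proof}

We now use that $m$ takes integer values. Put
$$\Delta_hm(s)=m(s+h)-m(s),\qquad\omega(h)=\|\Delta_hm\|_1,\qquad S(h)=\{\Delta_hm>0\}.$$
The positive part of $\Delta_hm$ has mean $\omega(h)/2$, and on $S(h)$ its values lie between $1$ and $O(\log p)$. So the density of $S(h)$ is at most $\omega(h)/2$. If $\omega(h)\ge\omega_0:=e^{-\ell^{16}}$, this density is at least $e^{-\ell^{17}}$. In that case any translate of $m'$ has mean $o(1)$ over $S(h)$, by the Cauchy--Schwarz inequality.

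\begin{lemma}\label{period}
There is $h\ne0$ with $\omega(h)<\omega_0$.
\end{lemma}

\begin{proof}
Suppose not. Let $\Gamma\subset\F_p$ consist of combinations, with coefficients $0,\pm1$, of at most $\ell^{40}$ generators. Let $H$ be the set of $h$ with $|\zeta^{\xi h}-1|\le\eta/\ell^{40}$ for all generators $\xi$. By the pigeonhole principle, $H$ has density at least $e^{-\ell^{41}}$. We have $|\zeta^{\xi h}-1|\le\eta$ for $\xi\in\Gamma$ and $h\in H$. So Lemma \ref{test}(1), applied to $H$, gives
\begin{equation}\label{mass}
\rho(\Gamma):=\sum_{\xi\in\Gamma}\rho(\xi)\le3B.
\end{equation}
Choose $0\ne h\in H$. Put $S=S(h)$ and $\Gamma'=\{\xi:|\beta_S(\xi)|\ge\eta\}$. Average $\Delta_hm$ over $S$. Lemmas \ref{mobius} and \ref{test}(2) give
$$1-o(1)\le\sum_\xi\rho(\xi)\,|\zeta^{\xi h}-1|\,|\beta_S(\xi)|\le3B\eta+\frac1{10}+2\rho(\Gamma'\setminus\Gamma).$$
So replacing $\Gamma$ by $\Gamma\cup\Gamma'$ increases $\rho(\Gamma)$ by at least $2/5$. By (b), it needs only $O(\ell^{31})$ new generators.

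Start from $\Gamma=\emptyset$ and do this $\lceil8B\rceil$ times. The number of generators is still $O(\ell^{38})$, but (\ref{mass}) fails. This proves Lemma \ref{period}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{equi}(1)]
Suppose $\|m-\delta\|_1>(\log p)^{-2}$. Then $\max\omega\ge\Av\omega>(\log p)^{-2}$. The multiples of the element $h$ of Lemma \ref{period} exhaust $\F_p$. Along them $\omega$ starts from $0$ and changes by less than $\omega_0$ at each step. So, with $r=\lfloor\ell^{15}\rfloor$, there are $h_1,\dots,h_r$ such that
$$10^{-i}\le\omega(h_i)(\log p)^2\le2\cdot10^{-i}.$$
In particular $\omega(h_i)\ge\omega_0$. Put $S_i=S(h_i)$ and $A_i=\prod_{l>i}(1+\frac12\Delta_{h_l})$. Each factor is an average of two translations, so
$$\|A_im-m\|_1\le\frac12\sum_{l>i}\omega(h_l)\le\frac{\omega(h_i)}9.$$
Hence $\Av(1_{S_i}\Delta_{h_i}A_im)\ge(\frac12-\frac29)\omega(h_i)$. So the mean of $\Delta_{h_i}A_im$ over $S_i$ is at least $1/2$.

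The Fourier multiplier of $\Delta_{h_i}A_i$ has modulus
$$2\,|\sin(\pi\xi h_i/p)|\prod_{l>i}|\cos(\pi\xi h_l/p)|.$$
By telescoping, the squares of these $r$ numbers add up to at most $4$. So the numbers themselves add up to at most $2\sqrt r$. Summing over $i$ and using Lemmas \ref{mobius} and \ref{test}(1), we get
$$\frac r3\le2\sqrt r\sum_\xi\rho(\xi)\max_i|\beta_{S_i}(\xi)|\le4B\sqrt r.$$
Thus $r\le144\,\ell^{14}$, which is false. This completes the proof of Proposition \ref{equi}.
\end{proof}

\section{Proof of Theorem \ref{main}(2) and Corollary \ref{linear}.}\label{proof}

Let $2n\le Kp$, with $p$ large, and let $F$ be a component of $X^g$. By Theorem \ref{main}(1), $\dim F$ is bounded in terms of $K$. Put $m(a)=m_a$ for $a\ne0$, and $m(0)=0$. By Proposition \ref{lef}, the hypothesis (\ref{hyp}) holds with $\lambda=K'\log p$, where $K'\ge K$ depends only on $K$.

Proposition \ref{equi}(1) gives $\|m-\delta\|_1\le(\log p)^{-2}$, where $\delta$ is the mean of $m$. Let $d$ be the integer nearest to $\delta$. As $m$ is integer-valued, $|d-\delta|\le(\log p)^{-2}$. Therefore
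$$|2n-dp|\le\sum_a|m_a-d|\le\frac{2p}{(\log p)^2}+\dim F\le\frac{3p}{(\log p)^2}.$$
In particular $d$ is the integer nearest to $2n/p$, so it does not depend on $F$.

Suppose $d=0$. Then $2n/p\le3(\log p)^{-2}$, so $F$ is a point by Theorem \ref{main}(1). Proposition \ref{lef} now gives (\ref{hyp}) with $\lambda=\log(n+1)$. This contradicts Proposition \ref{equi}(2). Hence $d\ge1$, and the proof of Theorem \ref{main} is complete.

Corollary \ref{linear}(2) follows at once. For (1), take $K=1$. If $p>2n$ and $p$ is large, then $d=1$ and $p-2n\le3p/(\log p)^2$. So $p\le4n$, and $p-2n\le12n/(\log(n+1))^2$. The finitely many remaining primes are covered by enlarging $C$.

\section{A few concluding remarks.}\label{rem}

The positivity in Section \ref{pos} also shows that Oguiso's count of fixed points is extremal.

\begin{proposition}
In the situation of Theorem \ref{main}, $g$ has at most $(n+1)p^{2n/(p-1)}$ isolated fixed points. Equality holds for the translations of order $p$ of $K_{p-1}(A)$.
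\end{proposition}

\begin{proof}
The contributions of an isolated fixed point to (\ref{AS}) for $g,g^2,\dots,g^{p-1}$ have product $p^{-2n}$. So their average is at least $p^{-2n/(p-1)}$. All the other terms are positive, which gives the bound. For $n=p-1$ the bound is $p^3$, the number in Theorem \ref{kummer}.
\end{proof}

The constants $p_0$ and $C$ are ineffective, because of Siegel's theorem. Our results concern prime orders only, and they do not decide whether ${\rm Aut}\,(X)$ acts faithfully on $H^*(X,\Z)$ for every hyperk\"ahler manifold. Finally, the factor $2$ between Corollary \ref{linear} and the Kummer examples would disappear if the following question had a negative answer.

\begin{question}
Can $2n/p$ tend to an odd integer as $p\to\infty$?
\end{question}

\end{document}
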